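# Complete quaternionic Kähler manifolds of arbitrary homotopy type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge2$. We prove that every countable connected CW complex of dimension at most $n$ is homotopy equivalent to a complete quaternionic Kähler $4n$-manifold of negative scalar curvature. For a finite complex, the metric can be chosen asymptotically quaternionic hyperbolic. In particular, every finitely presented group is the fundamental group of a closed quaternionic contact $(4n-1)$-manifold. The metrics are locally modelled on two explicit superpositions in Ionaş's quaternionic Kähler Gibbons–Hawking ansatz.

## 1. Introduction

Throughout, $n\ge 2$. A Riemannian $4n$-manifold is *quaternionic Kähler* (QK) if its holonomy lies in $Sp(n)Sp(1)$ and its scalar curvature is nonzero. In positive scalar curvature, completeness is very restrictive. LeBrun and Salamon [LS] proved that there are finitely many examples in each dimension up to scale, and proofs that all are symmetric appeared in 2026 [OAI, HLW]. We study the corresponding problem in negative scalar curvature: which fundamental groups and homotopy types do complete QK manifolds have?

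### Previous results

The known complete examples of negative scalar curvature come from special families:

- Alekseevsky's homogeneous spaces [Al] and their quotients.
- LeBrun's infinite-dimensional family on $\mathbb R^{4n}$ [Le].
- The c-map and its one-loop deformation [CHM, CDS]. From the latter, Cortés, Röser and Thung [CRT] obtained locally inhomogeneous aspherical examples whose fundamental groups are built from lattices.
- Examples obtained by reduction, by cohomogeneity one methods, or from bundles over hyperkähler manifolds [Ga, DS, Fo].

In dimension four, Calderbank and Singer [CS] used the toric ansatz of [CP] to construct complete self-dual Einstein manifolds with arbitrarily large $b_2$.

The general existence theorems are local. Biquard [Bi] showed that a real-analytic quaternionic contact manifold of dimension at least 11 is the conformal infinity of a QK metric on a collar. Duchemin [Du] treated dimension 7, where there is an integrability condition. Feix [Fe] and Kaledin [Ka] constructed hyperkähler metrics near the zero section of $T^*X$ for real-analytic Kähler manifolds $X$. Borówka [Bo], building on [BC], constructed the QK analogues of these germs and related them to Haydys's correspondence [Ha]. These theorems do not give completeness, and in the hyperkähler case completeness is known to be obstructed [Ab].

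### New results

A *quaternionic contact* (qc) structure on a $(4n-1)$-manifold is a corank three distribution $D$ with the following local description. It is the kernel of one-forms $\eta_1,\eta_2,\eta_3$, and $d\eta_i|_D=2\gamma(I_i\cdot,\cdot)$ for a positive definite quaternion-Hermitian structure $(\gamma,I_1,I_2,I_3)$ on $D$.

A metric on the interior of a compact manifold $\overline M$ is *asymptotically quaternionic hyperbolic* (AQH) if near each boundary point
$$g=\frac{\frac14d\rho^2+\eta_1^2+\eta_2^2+\eta_3^2}{\rho^2}+\frac{\gamma}{\rho}.$$
Here $\rho$ is a defining function, and $\eta_i,\gamma$ are smooth up to the boundary and define a qc structure there.

**Theorem A.** *Let $X_+$ be a complex $n$-manifold and $\psi$ a real-analytic function on it with regular value $0$. Suppose that $X=\{\psi\ge0\}$ is compact and connected, with strictly pseudoconvex or empty boundary. Let $L\to X_+$ be a holomorphic line bundle with a real-analytic Hermitian metric of positive curvature. Then for all large integers $k$, the interior of*
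$$\overline M_k=\{v\in T^*X\otimes L^{-2k}:\ |v|^2\le\psi\}$$
*carries a complete AQH quaternionic Kähler metric with $\mathrm{Ric}=-4(n+2)g$. Here $|\cdot|$ is any Hermitian norm.*

**Theorem B.** *The cotangent bundle of every Stein manifold of complex dimension $n$ carries a complete QK metric of negative scalar curvature.*

**Corollary C.** *Fix $n\ge2$.*

1. *Every countable connected CW complex of dimension at most $n$ is homotopy equivalent to a complete QK $4n$-manifold of negative scalar curvature. If the complex is finite, the metric can be chosen AQH.*
2. *Every complex projective $n$-manifold is homotopy equivalent to an AQH QK $4n$-manifold.*
3. *A group is the fundamental group of a complete QK $4n$-manifold if and only if it is countable. It is the fundamental group of an AQH one if and only if it is finitely presented.*
4. *A group is the fundamental group of a closed qc $(4n-1)$-manifold if and only if it is finitely presented. The qc manifold can be chosen to be the conformal infinity of a complete QK manifold.*

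To my knowledge these statements are new for every $n\ge2$. Parts 3 and 4 settle the fundamental group problem for the three classes named there. All our QK manifolds are noncompact. We do not address the existence of compact examples that are not locally symmetric.

### Method

Our two local models use the ansatz of Ionaş [Io]. A QK $4n$-manifold with $n+1$ commuting Killing fields is described on its hyperkähler cone, in moment map coordinates $\vec x_0,\dots,\vec x_n\in\mathbb R^3$, by a single potential $U$. The equations for $U$ are linear, so QK geometries can be superposed. We add a quadratic c-map potential to a monopole and to a dipole:
$$U_{\rm int}=|\vec x_0|-\sum_{A\ne0}\frac{|\vec x_0\times\vec x_A|^2}{2|\vec x_0|^3},\qquad
U_{\rm bd}=\frac{\vec x_0\cdot\vec x_1}{|\vec x_1|}-\sum_{A\neq1}\frac{|\vec x_1\times\vec x_A|^2}{2|\vec x_1|^3}.\tag{1}$$
In both cases $U$ reaches zero before the cone degenerates, and $\{U=0\}$ is a conformal infinity.

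We then construct a sequence of hyperkähler cones over $X$ all of whose rescaled limits are one of these two toric models. The boundary model is designed to interpolate between quaternionic hyperbolic geometry at $\partial X$ and the interior model. A compactness argument transfers completeness from the models.

## 2. Hyperkähler cones from holomorphic discs

We need a version of the Feix–Kaledin construction that is stable under perturbation far from the zero section. We use the polar multiplet equations of projective superspace [GK, LR] and prove what we need about them.

### 2.1 Stationary discs

Let $C$ be a complex $m$-manifold. A *potential* is a holomorphic function $K$ on an open set $\mathcal W\subset C\times\overline C$, such that exchanging the factors preserves $\mathcal W$ and conjugates $K$. In coordinates we write $K(Z,\tilde Z)$, the diagonal being $\tilde Z=\bar Z$. Every real-valued real-analytic function on $C$ extends to a potential near the diagonal, called its polarization.

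For a loop $h$ of Sobolev class $H^1$ on $|\zeta|=1$, put $h^*(\zeta)=\overline{h(-\zeta)}$. Thus $(c\zeta^l)^*=(-1)^l\bar c\,\zeta^{-l}$. Let $\Pi_-,\Pi_0,\Pi_+$ be the projections onto the negative, zero and positive Fourier modes.

Consider holomorphic discs $Z$ that lie in a chart of $C$, have $H^1$ boundary values, and satisfy $(Z,Z^*)\in\mathcal W$ on the circle. Set
$$Q=\partial_ZK(Z,Z^*),\qquad \Phi(Z)=(Z(0),\Pi_-Q).$$
Then $\Phi$ is a smooth map between open subsets of real Hilbert spaces. Call $Z$ *stationary* if $\Phi(Z)=(a,b/\zeta)$ for some $(a,b)\in T^*C$. Call a stationary disc *regular* if $D\Phi$ is invertible there.

These notions do not depend on the chart. A change of chart replaces $Q$ by $BQ$, where the matrix $B$ is holomorphic and invertible on the disc, and $\Pi_-(BQ)=\Pi_-(B\,\Pi_-Q)$. At a stationary disc the variation of this expression is
$$\Pi_-(B\,\delta\Pi_-Q)+\delta B(0)\,b/\zeta.$$
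The operator $\Pi_-B$ is invertible on negative modes, with inverse $\Pi_-B^{-1}$, and $\delta B(0)$ depends only on $\delta a$.

By the inverse function theorem, the regular stationary discs form a Hausdorff manifold $\mathcal N$, and $(a,b):\mathcal N\to T^*C$ is a local diffeomorphism. Let $I_1$ be the complex structure pulled back from $T^*C$.

**Lemma 1.** *There is a pseudo-hyperkähler structure $(G,I_1,I_2,I_3)$ on $\mathcal N$ whose Kähler forms $\Omega_i=G(I_i\cdot,\cdot)$ satisfy*
$$dQ(\zeta)\wedge dZ(\zeta)=\zeta^{-1}(\Omega_2+i\Omega_3)+2i\Omega_1+\zeta(\Omega_2-i\Omega_3),\qquad \Omega_2+i\Omega_3=db\wedge da.\tag{2}$$
*If the Levi form of $K$ at $a$ is nondegenerate of signature $(p,q)$, then the constant disc $a$ is regular and $G$ has signature $(4p,4q)$ there.*

*Proof.* The closed form $\omega(\zeta)=\sum dQ_i\wedge dZ^i$ has only Fourier modes $\ge-1$, and its $\zeta^{-1}$ coefficient is $db\wedge da$. It also equals $\sum K_{i\bar j}\,dZ^{*j}\wedge dZ^i$, so $\omega^*=-\omega$. This gives (2) with closed real forms $\Omega_i$.

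The polynomial $\zeta\omega(\zeta)$ has rank at most $2m$ on the circle, hence for all $\zeta$. Write it in blocks with respect to $T^{1,0}\oplus T^{0,1}$. Its $(2,0)$ block is invertible for small $\zeta$, so the Schur complement vanishes. To first order in $\zeta$, this says that $\Omega_1$ has type $(1,1)$. Write $\Omega_1=\frac i2h_{\alpha\beta}\,dw^\alpha\wedge d\bar w^\beta$ in holomorphic coordinates $w$, and let $\varpi$ be the matrix of $db\wedge da$. The second order term gives
$$\bar\varpi+h^T\varpi^{-1}h=0.$$
Thus $G=\Omega_1(\cdot,I_1\cdot)$ is nondegenerate. Define $I_2,I_3$ by $\Omega_i=G(I_i\cdot,\cdot)$. Since $\Omega_2+i\Omega_3$ has type $(2,0)$, we have $I_3=I_1I_2=-I_2I_1$. The matrix of $I_2^2$ is $\varpi h^{-T}\bar\varpi h^{-1}=-1$. The $\Omega_i$ are closed, so the structure is pseudo-hyperkähler by Hitchin's lemma [Hi, Lemma 6.8].

At a constant disc, $D\Phi(\delta Z)=\big(\delta Z(0),\,K_{i\bar j}(\Pi_+\delta Z^j)^*\big)$, which is invertible. On the submanifold of constant discs, $G$ restricts to the Levi form and $\Omega_2$ vanishes. Hence $I_2$ maps its tangent space isometrically onto its normal space, which gives the signature. ∎

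Let $\mathcal D(K)\subset T^*C$ be the set of $(a,b)$ for which the path $(a,\tau b)$, $0\le\tau\le1$, lifts to $\mathcal N$ starting at the constant disc $a$. Lifts under a local diffeomorphism are unique and persist under small changes of the path. So $\mathcal D(K)$ is open, and the endpoint of the lift defines a smooth section $\mathcal D(K)\to\mathcal N$. We pull back the structure of Lemma 1 to $\mathcal D(K)$.

Write $K_j\to K$ if every compact subset of the domain of $K$ eventually lies in the domain of $K_j$, and the convergence is uniform on it.

**Lemma 2.** *Suppose that $C$ is a single chart and $K_j\to K$. Then every compact subset of $\mathcal D(K)$ lies in $\mathcal D(K_j)$ for large $j$, and the pseudo-hyperkähler structures converge smoothly on it.*

*Proof.* Enlarge the compact set so that it is invariant under $b\mapsto\tau b$ for $\tau\in[0,1]$. The corresponding discs form a compact subset of $H^1$. On a neighbourhood of this subset, $\Phi_j\to\Phi$ with all derivatives, by the Cauchy estimates. The inverse function theorem, applied uniformly, gives locally unique nearby regular solutions of $\Phi_j(Z)=(a,b/\zeta)$. They converge smoothly as functions of $(a,b)$. By uniqueness they are constant when $b=0$, so they are the lifts that define $\mathcal D(K_j)$. Now use (2). ∎

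### 2.2 Cones

Let $C$ be the complement of the zero section in a holomorphic line bundle $\Lambda\to X_+$, so $m=n+1$. A chart and a local frame give coordinates $Z=(Z^0,\dots,Z^n)=(t,z)$, where $e^t$ is the fibre coordinate. A *cone potential* is a potential locally of the form $e^{t+\tilde t}\phi(z,\tilde z)$, with $t,\tilde t$ unrestricted.

Let $e_0=(1,0,\dots,0)$. An element $e^c\in\mathbb C^*$ acts on discs by
$$Z(\zeta)\mapsto Z(e^{-2i\operatorname{Im}c}\zeta)+c\,e_0.$$
This sends $Q(\zeta)$ to $e^{2\operatorname{Re}c}Q(e^{-2i\operatorname{Im}c}\zeta)$. On $\mathcal D(K)$ it is therefore the $I_1$-holomorphic action
$$(a,b)\mapsto(a+ce_0,\ e^{2c}b),\tag{3}$$
and it multiplies $\Omega_1$ by $e^{2\operatorname{Re}c}$. Let $E$ generate the action of real $c$. Then $I_1E$ generates the action of imaginary $c$. Put
$$U=G(E,E),\qquad\theta_0=G(E,\cdot),\qquad\theta_i=\iota_E\Omega_i,\qquad\mathcal H=\operatorname{span}(E,I_1E,I_2E,I_3E).$$

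**Lemma 3.** *We have $\nabla E=\mathrm{Id}$, $dU=2\theta_0$, and $d\theta_i=2\Omega_i$ for $i=1,2,3$. The function $U$ is invariant under $b\mapsto e^{i\alpha}b$. Moreover*
$$U=\Pi_0Q_0-2\,b\cdot Z'(0),\qquad db_I(I_2E)=-\frac{\partial U}{\partial a^I}.\tag{4}$$

*Proof.* By (2), $\mathcal L_E\Omega_i=2\Omega_i$ and $\mathcal L_EG=2G$. Since $I_1E$ preserves $\Omega_1$, the form $\theta_0=-\iota_{I_1E}\Omega_1$ is closed. The first three identities follow. Rotating $\zeta$ induces $b\mapsto e^{i\alpha}b$ and preserves $\Omega_1$, $I_1$ and $E$, hence $U$.

Along $E$ we have $(\delta Z,\delta Q)=(e_0,2Q)$. Along $I_1E$ we have $(\delta Z,\delta Q)=(ie_0-2i\zeta Z',-2i\zeta Q')$. Therefore
$$2iU=2i\Omega_1(E,I_1E)=\Pi_0\big[2Q\cdot(ie_0-2i\zeta Z')+2i\zeta Q_0'\big]=2i\,\Pi_0Q_0-4i\,b\cdot Z'(0).$$
Finally, $\iota_{I_2E}(db\wedge da)$ is a $(1,0)$-form with real part $-\theta_0$, so it equals $-\partial U$. ∎

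We use Swann's theorem in its local, indefinite form ([Sw, Theorem 5.9]; see also [Io, §3.2] and [ACDM, §1]). On a pseudo-hyperkähler $(4n+4)$-manifold with $\nabla E=\mathrm{Id}$ and $U>0$, the distribution $\mathcal H$ is integrable, and
$$g=\frac1{U^2}\sum_{i=0}^3\theta_i^2-\frac GU\tag{5}$$
descends to a pseudo-QK metric on local leaf spaces, with $\mathrm{Ric}=-4(n+2)g$. The tensor (5) has kernel $\mathcal H$ and equals $-G/U$ on $\mathcal H^\perp$. So the quotient metric is positive definite when $G$ has signature $(4,4n)$.

To form a global quotient we choose a *gauge*: a smooth, nowhere vanishing, $\mathbb C^*$-invariant $(1,0)$-vector field $V$ on $C$. The quotient
$$\mathcal E=\{(a,b)\in T^*C:\ b(V)=0\}/\mathbb C^*$$
by the action (3) is a smooth complex vector bundle of rank $n$ over $X_+$. A local frame of $\Lambda$ identifies it with the *slice* $\{t=0,\ b(V)=0\}$. For $V=\partial_t$ we get $\mathcal E=T^*X_+\otimes\Lambda^{-2}$.

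## 3. The two toric models

Suppose that $K=\kappa(Y)$ with $Y=Z+\tilde Z$. Let $F$ be a Legendre transform of $\kappa$, meaning a holomorphic function with $F(\bar\xi)=\overline{F(\xi)}$ and $\nabla\kappa\circ\nabla F=\mathrm{id}$. The next lemma is the ansatz of [Io] in its Legendre transform form (compare [HKLR] and [Io, §5]). Its formulas are linear in $F$.

**Lemma 4.** *Let $\xi(\zeta)=b/\zeta+x-\bar b\zeta$, with $x\in\mathbb R^m$, take values in the domain of $F$ for $|\zeta|=1$. If $a+\bar a=\Pi_0\nabla F(\xi)$, then*
$$Z=a+\Pi_+\nabla F(\xi)$$
*is stationary, with $Q=\xi$. It is regular if the Higgs field $\Gamma=\Pi_0\nabla^2F(\xi)$ is invertible.*

*Proof.* Since $\xi^*=\xi$, we have $Z+Z^*=\nabla F(\xi)$, so $Q=\xi$. An arbitrary variation satisfies $\delta Z+\delta Z^*=\nabla^2F(\xi)\,\delta Q$, where $\nabla^2F(\xi)$ is invertible and $\delta Q^*=\delta Q$. Hence $\delta Z$ is freely parametrized by $\operatorname{Im}\delta a$, the real vector $\Pi_0\delta Q$, and $\Pi_-\delta Q$. In these parameters, $2\operatorname{Re}\delta a$ equals $\Gamma\,\Pi_0\delta Q$ plus a term depending only on $\Pi_-\delta Q$. So $D\Phi$ is invertible when $\Gamma$ is. ∎

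For $y\in\mathbb C\setminus(-\infty,-\frac12]$ put
$$\sigma(y)=\sqrt{1+2y}-1,\qquad f(y)=\sigma(y)\,e^{\sigma(y)}.$$
Then $y=\sigma+\frac12\sigma^2$ and $f'=e^\sigma$. Each model consists of a cone potential over $\mathbb C^n$, a gauge $\partial/\partial Z^\star$ for a distinguished index $\star$, and a base point $z_\circ$.

**Interior model.** Here $\star=0$, $z_\circ=0$, and
$$\kappa=\exp\Big(Y_0-\tfrac12\sum_{A\ge1}Y_A^2\Big),\qquad F=\xi_0\log\xi_0-\xi_0-\sum_{A\ne0}\frac{\xi_A^2}{2\xi_0}.$$

**Boundary model.** Here $\star=1$, $z_\circ=(y/2,0,\dots,0)$ for some $y\ge0$, and
$$\kappa=e^{Y_0}f\Big(Y_1-\tfrac12\sum_{A\ge2}Y_A^2\Big),\qquad F=\xi_0\log\xi_1-\sum_{A\ne1}\frac{\xi_A^2}{2\xi_1}.$$

In the first case $\nabla\kappa\circ\nabla F=\mathrm{id}$ is immediate for $\operatorname{Re}\xi_0>0$. In the second, take $\operatorname{Re}\xi_1>0$ and $\operatorname{Re}(\xi_0/\xi_1)>-1$. At $Y=\nabla F(\xi)$ the argument of $f$ is $\sigma+\frac12\sigma^2$ with $\sigma=\xi_0/\xi_1$. Also $e^{Y_0+\sigma}=\xi_1$ and $Y_A=-\xi_A/\xi_1$ for $A\ge2$. The identity follows.

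We use $z$ and $v=(b_A)_{A\ne\star}$ as coordinates on the slice $\{t=0,\ b_\star=0\}$.

**Lemma 5.** *In either model, the following hold along the whole fibre $z=z_\circ$ of the slice.*

1. *The fibre lies in $\mathcal D(K)$, and $G$ has signature $(4,4n)$.*
2. *The tangent space of the slice is complementary to $\mathcal H$.*
3. *$U$ is a smooth function of $|v|^2$ with negative derivative, and $U<0$ for large $|v|$.*

*Proof.* Take $u_A\in\mathbb C$ for $A\neq\star$, put $r=\sum|u_A|^2$, and let $\mu>0$.

*Interior model.* Take $\xi_0=\mu$ and $\xi_A=\mu(u_A/\zeta-\bar u_A\zeta)$. Then $v=\mu u$ and $(Z^A)'(0)=\bar u_A$. Lemma 4 and (4) give
$$a+\bar a=(\log\mu-r,0,\dots,0),\qquad U=\mu(1-2r),\qquad \mu\Gamma=\operatorname{diag}(1+2r,-1,\dots,-1).$$
On the fibre $a=0$ we have $\mu=e^r$. As $r$ runs over $[0,\infty)$, so does $|v|^2=re^{2r}$, with positive derivative. The discs are regular, and constant at $r=0$. The function $U=e^r(1-2r)$ has derivative $-e^r(1+2r)$ and is eventually negative.

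If instead we vary $\mu$ with $b$ fixed, then $r=|b|^2/\mu^2$. Hence $dU=(1+2r)\,d\mu$ and $d(a^0+\bar a^0)=(1+2r)\,d\mu/\mu$. So $\partial U/\partial a^0=\mu$.

*Boundary model.* For $s>-1$ take
$$\xi_1=\mu,\qquad\xi_0=\mu(s+u_0/\zeta-\bar u_0\zeta),\qquad\xi_A=\mu(u_A/\zeta-\bar u_A\zeta)\quad(A\ge2).$$
On the circle $\operatorname{Re}(\xi_0/\xi_1)=s$, so Lemma 4 applies. Again $v=\mu u$ and $(Z^A)'(0)=\bar u_A$ for $A\ne1$. We obtain
$$a+\bar a=(\log\mu-s,\ s+\tfrac12s^2-r,\ 0,\dots,0),\qquad U=\mu(s-2r),$$
$$\mu\Gamma=\begin{pmatrix}-1&1+s\\1+s&2r-s-s^2\end{pmatrix}\oplus(-\mathrm{Id}_{n-1}).$$
The $2\times2$ block has determinant $-(1+s+2r)<0$, so the discs are regular.

On the fibre over $z_\circ$ we have $\mu=e^s$ and $r=s+\frac12s^2-y$, with $s\ge\sigma(y)\ge0$. The disc is constant at $s=\sigma(y)$, and $|v|^2=re^{2s}$ runs over $[0,\infty)$ with positive derivative. The function $U=e^s(2y-s-s^2)$ is eventually negative, and
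$$dU/ds=-e^s(1+s+2r)<0.$$

If instead we vary $s$ with $b$ fixed and $a^0=0$, then $r=|b|^2e^{-2s}$. Hence $dU=\mu(1+s+2r)\,ds$ and $d(a^1+\bar a^1)=(1+s+2r)\,ds$. So $\partial U/\partial a^1=\mu$.

In both models we have proved (3) and the inclusion in (1). At $r=0$ the Levi form is $\Gamma^{-1}$, of signature $(1,n)$. Lemma 1 and continuity give the signature of $G$.

For (2), the vectors $E$ and $I_1E$ are tangent to $\{b_\star=0\}$, and $dt$ takes the values $1$ and $i$ on them. By (4), $db_\star$ takes the values $-\mu$ and $-i\mu$ on $I_2E$ and $I_3E$. So $(dt,db_\star):\mathcal H\to\mathbb C^2$ is an isomorphism. ∎

With $\vec x_I=(x_I,2b_I)\in\mathbb R\times\mathbb C$, the two expressions for $U$ in this proof are exactly the potentials (1).

## 4. A completeness criterion

Consider cone potentials $K_j$ on line bundles $\Lambda_j\to X_+$, gauges $V_j$, and points $x_j\in X_+$. We say that these data *converge to a model* if there are holomorphic charts around $x_j$, whose images eventually contain every compact subset of $\mathbb C^n$, and holomorphic frames of $\Lambda_j$, in which:

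- $x_j\to z_\circ$;
- $K_j$ converges to the model potential;
- $V_j$, multiplied by a nowhere vanishing function of $z$, converges to $\partial/\partial Z^\star$ in $C^\infty_{\rm loc}$.

**Proposition 6.** *Let $X=\{\psi\ge0\}\subset X_+$, where either $X$ is compact and $0$ is a regular value of $\psi$, or $\psi\equiv1$. Let $(K_k,V_k)$, $k\ge1$, be cone potentials with gauges. Assume that on the diagonal $K_k$ is defined over a neighbourhood of $X$ and equals $\psi$ times a positive smooth function. Assume also:*

$(*)$ *For all sequences $k_j\to\infty$ and $x_j\in X$, a subsequence of $(K_{k_j},V_{k_j},x_j)$ converges to a model.*

*Then for large $k$, the interior of $\{v\in\mathcal E_k:|v|^2\le\psi\}$ carries a complete QK metric with $\mathrm{Ric}=-4(n+2)g$. It is AQH if $X$ is compact.*

*Proof.* **Step 1: control over each point.** Call $x\in X$ *good for $k$* if there are a coordinate ball $B\ni x$, a frame of $\Lambda_k$ and a linear trivialization of the slice over $\overline B$, and constants $\beta,c>0$, such that on $P=\overline B\times\{|v|\le\beta\}$:

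- (a) $P\subset\mathcal D(K_k)$, and $G$ has signature $(4,4n)$;
- (b) the slice is complementary to $\mathcal H$;
- (c) $\frac d{d\tau}U(z,\tau v)\big|_{\tau=1}\le-c|v|^2$, and $U<0$ where $|v|=\beta$.

Suppose that a sequence converges to a model. Its slices are graphs over the $(z,v)$-space and converge smoothly to the model slice. By Lemma 5, conditions (a)–(c) hold on the model fibre over $z_\circ$ for suitable $\beta$ and $c$. They persist under smoothly small changes, after decreasing $c$. For (c) this uses $d_vU(z,0)=0$, which always holds by the circle invariance in Lemma 3.

By Lemma 2, conditions (a)–(c) therefore hold for large $j$ on a fixed set $P$, with $B$ centred at $z_\circ$. Moreover $U$, $\theta_i$ and $G$ converge smoothly on $P$. In particular $x_j$ is eventually good. By $(*)$, every point of $X$ is good once $k$ is large. Fix such a $k$.

**Step 2: the manifold.** Let $\overline M\subset\mathcal E_k|_X$ consist of the vectors $v$ whose segment $[0,1]v$ lies in $\mathcal D(K_k)\cap\{U\ge0\}$. By (4), $U=K_k$ on the zero section. Together with (c), this shows that the part of $\overline M$ over $\overline B$ is $P\cap\{U\ge0\}$.

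We have $dU\ne0$ on $\{U=0\}$. For $v\neq0$ this follows from (c), and for $v=0$ from $d\psi\ne0$ on $\partial X$. So $\overline M$ is a smooth manifold with boundary, proper over $X$, with interior $M=\{U>0\}$.

By (a), (b) and Swann's theorem, (5) defines a Riemannian QK metric on each slice. A change of frame moves the slice along the leaves of $\mathcal H$. Hence these structures agree and define a QK metric $g$ on $M$.

To identify $\overline M$, evaluate $U$ on representatives lying over unit vectors of $\Lambda_k$, for some Hermitian metric. This gives a function $u(x,v)$ on an open subset of $\mathcal E_k$. Put
$$u_\tau(x,v)=u(x,0)+\tau^{-2}\big(u(x,\tau v)-u(x,0)\big),\qquad 0\le\tau\le1.$$
This family is smooth at $\tau=0$, where it equals $u(x,0)-\|v\|^2$ for a Hermitian norm. Define $\overline M_\tau$ from $u_\tau$ as above. By (c), these are manifolds with regular boundary, and their union is proper over $X\times[0,1]$. Apply Ehresmann's theorem over $[0,1]$ if $X$ is compact, and over $X\times[0,1]$ if $\psi\equiv1$. It gives $\overline M\cong\overline M_0\cong\{|v|^2\le\psi\}$.

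**Step 3: the boundary.** Where $U=0$, the space $\mathcal H$ is totally null of dimension four, in a space of signature $(4,4n)$. So $-G$ is positive definite on the quaternionic vector space $\mathcal H^\perp/\mathcal H$, which has real dimension $4n-4$.

At such a point the forms $\theta_0,\dots,\theta_3$ vanish on $\mathcal H$. By (b) they remain independent on the slice, and their common kernel $D$ there maps isomorphically onto $\mathcal H^\perp/\mathcal H$. This description of $D$ does not depend on the frame. Put $\eta_i=-\theta_i$ and $\gamma=-G$. By Lemma 3, $D\subset T\partial\overline M$ and $d\eta_i|_D=2\gamma(I_i\cdot,\cdot)$. Thus $D$ is a qc structure, and (5) has the AQH form with $\rho=U$.

**Step 4: completeness.** Suppose that $g$ is incomplete for a sequence $k_j\to\infty$. Choose paths $\alpha_j$ of length at most $1/j$ that leave every compact subset of the corresponding manifold $M$. Let $x_j$ be the projection of the starting point of $\alpha_j$. Pass to a subsequence converging to a model, and take the fixed set $P$ of Step 1, with Euclidean metric $g_0$. We claim that for large $j$
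$$g\ge c'\Big(\frac{dU^2}{U^2}+\frac{g_0}{U}\Big)\quad\text{on }P\cap\{U>0\},\tag{6}$$
with $c'>0$ independent of $j$.

By the linear algebra of Step 3, applied in the model, there is $A$ such that $A\sum\theta_i^2-G$ is positive definite on a compact neighbourhood of $P\cap\{U=0\}$ in $P$. Shrink the neighbourhood so that $U<1/(2A)$ on it. Both properties then hold uniformly for large $j$. Where $U>0$ in this neighbourhood,
$$U^2g=\sum\theta_i^2-UG\ \ge\ \tfrac12\sum\theta_i^2+U\Big(A\sum\theta_i^2-G\Big),$$
which gives (6). Outside the neighbourhood, $|U|$ is bounded below. There (6) follows from convergence to the positive definite model metric.

The function $U$ is uniformly bounded above on $P$. So (6) shows that for large $j$ the projection of $\alpha_j$ stays in $B$, and $\log U$ is bounded along $\alpha_j$. Thus $\alpha_j$ stays in a compact subset of $M$, a contradiction. ∎

We will recognize the interior model by the following lemma.

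**Lemma 7.** *Let $K_j=\exp(t+\tilde t-H_j(z,\tilde z))$ for $|z|,|\tilde z|<r_j$. Suppose that $|H_j|\le A_j$, that the Levi form of $H_j$ at $0$ is at least $\lambda_j>0$, and that*
$$A_j(\lambda_jr_j^2)^{-3/2}\to0.$$
*Make a linear change of $z$ that turns this Levi form into the identity. Then, after a change of frame, $K_j$ converges to the interior model potential.*

*Proof.* The Cauchy estimates give $\lambda_jr_j^2=O(A_j)$. So $\lambda_jr_j^2\to\infty$, and the new charts exhaust $\mathbb C^n$. A change of frame replaces $H_j$ by
$$H_j(z,\tilde z)-H_j(z,0)-H_j(0,\tilde z)+H_j(0,0).$$
By the Cauchy estimates, in the new coordinates this equals $z\cdot\tilde z+O\big(A_j(\lambda_jr_j^2)^{-3/2}\big)$ on compact sets. Taking $t+\frac12z\cdot z$ as the new coordinate $t$ turns $\exp(t+\tilde t-z\cdot\tilde z)$ into the model potential. ∎

## 5. Proof of Theorem A

Let $\varphi$ denote the local weights of the metric on $L$. They are strictly plurisubharmonic, and the squared norm on $L^k$ is $e^{t+\bar t-k\varphi}$.

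Replace $\psi$ by $\varepsilon_0(1-e^{-A\psi})$, which does not change the diffeomorphism type of $\overline M_k$. For large $A$, the function $-\psi$ becomes strictly plurisubharmonic near $\partial X$. Then $-\sqrt{2\psi}$ is plurisubharmonic on the inner side of that neighbourhood. Taking $\varepsilon_0$ small handles the remaining compact set, so that
$$\varphi-\sqrt{2\psi}\ \text{ is strictly plurisubharmonic on }\{\psi>0\}.\tag{7}$$

Polarize $\psi$ and the metric on $L$ over a fixed neighbourhood of the diagonal. On $\Lambda_k=L^k$ define
$$K_k=e^{t+\tilde t-k\varphi}\,f(k^2\psi)$$
wherever $k^2\psi\notin(-\infty,-\frac12]$. On the diagonal this is $\psi$ times a positive function.

Choose a smooth $(1,0)$-field $\nu$ with $\nu(\psi)=1$ on a neighbourhood of $\partial X$. Choose a cutoff $0\le\chi\le1$ supported there and equal to $1$ near $\partial X$. If $\partial X$ is empty, take $\chi=0$. Define the gauge
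$$V_k=k(1-\chi)\,\partial_t+\chi\big(\nu+k\,\nu(\varphi)\,\partial_t\big).$$
The last bracket is the horizontal lift of $\nu$ for the Chern connection, so $V_k$ is globally defined. The straight homotopy from $V_k$ to $\partial_t$ vanishes nowhere. Hence $\mathcal E_k\cong T^*X_+\otimes L^{-2k}$. Since $f'/f=1/\sigma$, on $\{\psi>0\}$ we have
$$V_k(\log K_k)=k(1-\chi)+\frac{k^2\chi}{\sigma(k^2\psi)}.\tag{8}$$

It remains to verify $(*)$.

**Coordinates near the boundary.** At each $x$ near $\partial X$, a linear and a quadratic change of variables give centred holomorphic coordinates in which
$$\psi=\psi(x)+p+O_3,\qquad p=z^1+\tilde z^1-\tfrac12\sum_{A\ge2}(z^A+\tilde z^A)^2.$$
Here $O_3$ denotes terms of weight at least three, where $z^1,\tilde z^1$ have weight two and the other variables have weight one. Choose a frame of $L$ in which $\varphi$ and $d\varphi$ vanish at $x$. The sizes of these charts and all bounds are uniform in $x$. Substitute $(\varepsilon^2z^1,\varepsilon z^2,\dots,\varepsilon z^n)$ for $z$. As $\varepsilon\to0$ we get, with all derivatives on compact sets,
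$$\varepsilon^{-2}(\psi-\psi(x))\to p,\qquad\varphi=O(\varepsilon^2),\qquad\varepsilon^2\nu\to\partial/\partial z^1.\tag{9}$$

Now let $k=k_j\to\infty$ and $x_j\in X$, and put $\delta=\psi(x_j)$. After passing to a subsequence, one of the following cases holds.

**Case 1: $k^2\delta\to y<\infty$.** Use (9) with $\varepsilon=1/k$. Then $k\varphi\to0$ and $k^2\psi\to y+p$. Hence $K_k\to e^{t+\tilde t}f(y+p)$ and $k^{-2}V_k\to\partial/\partial z^1$. After translating $z^1$ by $y/2$, this is convergence to the boundary model.

**Case 2: $N=k\sqrt\delta\to\infty$.** We may assume that $x_j$ converges. If $\delta\to0$, use (9) with $\varepsilon=\sqrt\delta$. If $\delta\to\delta_\infty>0$, use a fixed chart and frame, recentred at $x_j$.

In both situations, on a fixed small ball in $(z,\tilde z)$, the function $\psi/\delta$ converges and stays within $\frac12$ of $1$. Writing $\sigma=\sigma(k^2\psi)$, we have
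$$\sigma/N-\sqrt{2\psi/\delta}\to0.$$
Now $K_k=\exp(t+\tilde t-H)$ with $H=k\varphi-\sigma-\log\sigma$. So $H/N$ converges uniformly to
$$-\sqrt{2(1+p)}\quad\text{if }\delta\to0,\qquad\qquad\delta_\infty^{-1/2}\big(\varphi-\sqrt{2\psi}\big)\quad\text{if }\delta\to\delta_\infty>0.$$
Both limits have positive definite Levi form at the origin, the first by direct differentiation and the second by (7). Lemma 7 applies with $r_j$ fixed and $A_j,\lambda_j$ comparable to $N$. Thus, after a linear magnification of size comparable to $\sqrt N$, the potentials converge to the interior model.

For the gauge, consider $V'=V_k/V_k(\log K_k)$. Before the magnification, its $z$-components are $O(1/N)$ with all derivatives:

- If $\delta\to0$, then $\chi=1$, and by (8) these components are $(\sigma/N^2)(\varepsilon^2\nu)$.
- If $\delta\to\delta_\infty>0$, then (8) divided by $k$ converges smoothly to the positive function $1-\chi+\chi/\sqrt{2\psi}$. The $z$-components of $V_k$ are those of $\chi\nu$, which is independent of $k$.

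After the magnification, the $z$-components of $V'$ are $O(N^{-1/2})$ with all derivatives. Since $V'(\log K_k)=1$ and $\log K_k$ converges smoothly, it follows that $V'\to\partial_t$.

This proves $(*)$, and Proposition 6 gives Theorem A. ∎

## 6. Proof of Theorem B

Embed the Stein manifold $X$ properly in some $\mathbb C^d$. Let $\rho$ be the squared Euclidean norm, polarized on all of $X\times\overline X$. The sublevel sets of $\rho$ are compact, so there is a nondecreasing function $T:[0,\infty)\to[1,\infty)$ with the following property. Each point $x$, with $s=\rho(x)$, is the centre of a chart onto the unit ball in which
$$|\rho(z,\tilde z)-s|\le T(s)(|z|+|\tilde z|),$$
and the Levi form of $\rho$ at $0$ is at least $1/T(s)$.

We need a function that grows faster than $T$ but has a controlled holomorphic extension. For each $k$, choose a nondecreasing sequence $s_l\to\infty$ with $\#\{l:s_l\le s\}\ge k+T(s)$ for all $s\ge0$. Define the entire function
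$$q_k(w)=\sum_{l\ge1}e^{l(w-s_l)}.$$
It is convex on $\mathbb R$, and $q_k'(s)\ge q_k(s)\ge k+T(s)$ for $s\ge0$.

Fix $s\geq0$, and put $q=q_k(s)$ and $l_0=\lceil3q\rceil\le4q$. Then $s_{l_0}-s\ge1/l_0$. Otherwise each of the first $l_0$ terms of $q_k(s)$ would exceed $1/e$, giving $q>l_0/e>q$. Therefore, for complex $|w|\le1/(8q)$,
$$|q_k'(s+w)|\le e^{1/2}l_0q+\sum_{l\ge l_0}l\,e^{-l/(2l_0)}\le2l_0q+4l_0^2\le72q^2.\tag{10}$$

On the trivial line bundle take $V_k=\partial_t$ and
$$K_k=\exp(t+\tilde t-H_k),\qquad H_k=\exp(q_k\circ\rho).$$
In the chart at $x$, let $r=1/(144q^3)$. For $|z|,|\tilde z|<r$ we have $|\rho-s|\le1/(72q^2)$. So (10) gives $|H_k|\le e^{q+1}$. By convexity, the Levi form of $H_k$ at $0$ is at least $e^qq_k'(s)/T(s)\ge e^q$.

The quantity in Lemma 7 is thus at most a constant times $q^9e^{-q/2}$. Since $q\ge k$, this tends to zero as $k\to\infty$, uniformly in $x$. Hence $(*)$ holds, always with the interior model. Proposition 6, with $\psi\equiv1$, gives a complete QK metric of negative scalar curvature on the open unit disc bundle of $T^*X$. This bundle is diffeomorphic to $T^*X$. ∎

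## 7. Proof of Corollary C

We use a standard consequence of the existence theorems of Eliashberg [El] and Gompf [Go]. For $n\ge2$, every countable connected CW complex of dimension at most $n$ is homotopy equivalent to a Stein $n$-manifold. Every finite one is homotopy equivalent to a compact Stein domain $\{\varphi\le c\}$, with $\varphi$ strictly plurisubharmonic and $c$ a regular value.

For $n\ge3$, one thickens the complex to a parallelizable $2n$-dimensional handlebody with handles of index at most $n$, and applies Eliashberg's theorem. For $n=2$, one takes a homotopy equivalent presentation complex, attaches a 1-handle for each generator, and attaches a 2-handle along a Legendrian representative of each relator, with framing one less than the contact framing.

**Part 1.** The countable case follows from Theorem B. In the finite case, approximate $\varphi$ in $C^2$ by a real-analytic function, which does not change the diffeomorphism type of the domain. Apply Theorem A with $\psi=c-\varphi$ and the trivial line bundle with weight $\varphi$. The manifold $\overline M_k$ deformation retracts onto $X$.

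**Part 2.** Apply Theorem A with $\psi=1$ and $L=\mathcal O(1)$, carrying the Fubini–Study metric.

**Part 3.** Apply part 1 to a presentation 2-complex of the group. Conversely, manifolds have countable fundamental groups, and compact manifolds with boundary have finitely presented ones.

**Part 4.** Given a finitely presented group, take an AQH manifold $\overline M_k$ with that fundamental group from part 1. Its boundary is a closed qc manifold. The zero section $X$ has codimension $2n$ and meets $\partial\overline M_k$ transversally along $\partial X$. Its complement deformation retracts radially onto $\partial\overline M_k\setminus\partial X$. By general position, the pair $(\overline M_k,\partial\overline M_k)$ is therefore $(2n-1)$-connected. Since $n\ge2$, the boundary is connected and $\pi_1(\partial\overline M_k)\cong\pi_1(\overline M_k)$. The converse holds for every closed manifold. ∎

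## References

- [Ab] A. Abasheva, *Feix–Kaledin metric on the total spaces of cotangent bundles to Kähler quotients*, arXiv:2007.05773.
- [Al] D. V. Alekseevsky, *Classification of quaternionic spaces with a transitive solvable group of motions*, Math. USSR Izv. 9 (1975).
- [ACDM] D. V. Alekseevsky, V. Cortés, M. Dyckmanns, T. Mohaupt, *Quaternionic Kähler metrics associated with special Kähler manifolds*, J. Geom. Phys. 92 (2015).
- [Bi] O. Biquard, *Métriques d'Einstein asymptotiquement symétriques*, Astérisque 265 (2000).
- [Bo] A. Borówka, *Quaternion-Kähler manifolds near maximal fixed points sets of $S^1$-symmetries*, arXiv:1904.08474.
- [BC] A. Borówka, D. Calderbank, *Projective geometry and the quaternionic Feix–Kaledin construction*, arXiv:1512.07625.
- [CP] D. Calderbank, H. Pedersen, *Selfdual Einstein metrics with torus symmetry*, J. Differential Geom. 60 (2002).
- [CS] D. Calderbank, M. Singer, *Einstein metrics and complex singularities*, Invent. Math. 156 (2004).
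- [CDS] V. Cortés, M. Dyckmanns, S. Suhr, *Completeness of projective special Kähler and quaternionic Kähler manifolds*, Springer INdAM Ser. 23 (2017).
- [CHM] V. Cortés, X. Han, T. Mohaupt, *Completeness in supergravity constructions*, Comm. Math. Phys. 311 (2012).
- [CRT] V. Cortés, M. Röser, D. Thung, *Complete quaternionic Kähler manifolds with finite volume ends*, Ann. Inst. Fourier 75 (2025).
- [DS] A. Dancer, A. Swann, *Quaternionic Kähler manifolds of cohomogeneity one*, Internat. J. Math. 10 (1999).
- [Du] D. Duchemin, *Quaternionic contact structures in dimension 7*, Ann. Inst. Fourier 56 (2006).
- [El] Y. Eliashberg, *Topological characterization of Stein manifolds of dimension $>2$*, Internat. J. Math. 1 (1990).
- [Fe] B. Feix, *Hyperkähler metrics on cotangent bundles*, J. Reine Angew. Math. 532 (2001).
- [Fo] U. Fowdar, *Einstein metrics on bundles over hyperKähler manifolds*, arXiv:2105.04254.
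- [Ga] K. Galicki, *Multi-centre metrics with negative cosmological constant*, Class. Quantum Grav. 8 (1991).
- [GK] S. J. Gates, S. Kuzenko, *The CNM-hypermultiplet nexus*, Nucl. Phys. B 543 (1999).
- [Go] R. Gompf, *Handlebody construction of Stein surfaces*, Ann. of Math. 148 (1998).
- [Ha] A. Haydys, *HyperKähler and quaternionic Kähler manifolds with $S^1$-symmetries*, J. Geom. Phys. 58 (2008).
- [Hi] N. Hitchin, *The self-duality equations on a Riemann surface*, Proc. London Math. Soc. 55 (1987).
- [HKLR] N. Hitchin, A. Karlhede, U. Lindström, M. Roček, *Hyperkähler metrics and supersymmetry*, Comm. Math. Phys. 108 (1987).
- [HLW] Z. Hu, K. Liu, X. Wan, *Transverse rational curves and the LeBrun–Salamon conjecture*, arXiv:2610.10410.
- [Io] R. A. Ionaş, *An analogue of the Gibbons–Hawking Ansatz for quaternionic Kähler spaces*, arXiv:1901.11166.
- [Ka] D. Kaledin, *Hyperkähler structures on total spaces of holomorphic cotangent bundles*, arXiv:alg-geom/9710026.
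- [Le] C. LeBrun, *On complete quaternionic-Kähler manifolds*, Duke Math. J. 63 (1991).
- [LS] C. LeBrun, S. Salamon, *Strong rigidity of positive quaternion-Kähler manifolds*, Invent. Math. 118 (1994).
- [LR] U. Lindström, M. Roček, *Properties of hyperkähler manifolds and their twistor spaces*, Comm. Math. Phys. 293 (2010).
- [OAI] OpenAI, *Contact Fano manifolds and the LeBrun–Salamon conjecture*, preprint (2026), github.com/openai/math.
- [Sw] A. Swann, *HyperKähler and quaternionic Kähler geometry*, Math. Ann. 289 (1991).
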